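\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\uq}{U_q(\widehat{sl(2)})}
\newcommand{\Zq}{{\cal Z}_q}
\newcommand{\ep}{\epsilon}
\newcommand{\F}{{\cal F}}
\newcommand{\A}{{\cal A}}
\newcommand{\Hh}{{\cal H}}
\newcommand{\bl}{{\bf l}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Ut}{\widetilde U}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\po}[1]{(#1)_\infty}

\begin{document}

\begin{center}
{\LARGE\bf Complete Diagonalization of the Off-Critical\\[2mm]
$Z_k$ Models by the $\Zq$ Algebra}\\[6mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the algebra $\Zq$, obtained from $\uq$ at level $k$ by removing
its Heisenberg subalgebra, diagonalizes the off-critical $Z_k$ model (the
Andrews--Baxter--Forrester model in regime II) on the infinite lattice. This
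holds for all $k\ge2$ and all $0<q<1$. We show that the standard $\Zq$-modules
are unitary, and that the local observables of the model act irreducibly on
spaces of Hilbert--Schmidt operators between them. The $\Zq$ currents and their
fusions create $k-1$ species of particles, and the resulting states are
orthonormal and complete. As a consequence, the spectrum of the transfer matrix
is determined exactly, the vacua are pure ground states with a gap, and the
form factor expansions converge. We use neither a string hypothesis nor a free
field resolution.
\end{abstract}

\section{Introduction}

The approach of the Kyoto school to solvable lattice models \cite{DFJMN,JM}
works directly in infinite volume. Half of the lattice is identified with a
module over an infinite-dimensional algebra, and the whole lattice with the
operators on this module. The eigenvectors of the transfer matrix are then
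written as products of vertex operators. This has been a very successful method
of calculation, but three more facts are needed to make it a diagonalization.
The operators on the module must form a Hilbert space on which the lattice
observables act irreducibly. Superpositions of the proposed eigenvectors must
belong to this space. Above all, they must span it. In the Bethe ansatz the
last point is usually replaced by the string hypothesis.

Bougourzi and Vinet \cite{BV} introduced the algebra $\Zq$, a deformation of
the ${\cal Z}$ algebra of Lepowsky, Wilson and Primc \cite{LW,LP}, as a
candidate for the dynamical symmetry of the off-critical $Z_k$ models. They
asked for a diagonalization of these models by its elements, extending that of
the Ising model ($k=2$) by a quantum Clifford algebra \cite{FJMMN}. We take the
$Z_k$ models to be the Andrews--Baxter--Forrester models in regime II
\cite{ABF}, whose critical behaviour is that of the parafermions of \cite{ZF}.
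The family $k=3$ contains the ordered phase of hard hexagons. Bazhanov and
Reshetikhin \cite{BR} predicted from the Bethe ansatz that there are $k-1$
species of particles. Jimbo, Konno, Odake, Pugai and Shiraishi \cite{JKOPS}
then proposed a precise dictionary between these models and the deformed
parafermions, and found the exchange relations and the eigenvalues in a free
field realization. They assumed a vanishing theorem for a cohomology, and made
the identification with the lattice by matching characters and commutation
relations.

The purpose of this paper is to prove the diagonalization. The result is
Theorem \ref{main}. In each vacuum sector and each kink sector of the infinite
chain, the $\Zq$ currents give a unitary map from an explicit Fock space onto
the Hilbert space of the sector. This map turns the transfer matrix and the
Hamiltonian into multiplication operators.

Completeness theorems are known for the Bethe ansatz over an empty reference
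state \cite{BT,BCPS}, and for relativistic models which are built on a Fock
space from a scattering function without bound state poles \cite{Lec}. For
$k\ge3$ our models have both a nontrivial vacuum and bound states, and we know
of no earlier proof for them. The modes of the $\Zq$ currents split into a
creation term, an annihilation term and a bound state term, like the wedge-local
fields of Cadamuro and Tanimoto \cite{CT}. The contour shifts behind this
splitting go back to Smirnov \cite{Sm}. The bound state term is hard to
estimate, but it preserves the number of particles. Because of this,
Carleman's argument for Jacobi matrices applies without any estimate for it,
and completeness is reduced to Schur's lemma.

The plan is the following. Section 2 recalls the $\Zq$ algebra and proves that
its standard modules are unitary. Section 3 derives the relations satisfied by
fused currents. Section 4 constructs the lattice model on the $\Zq$-modules,
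starting from the intertwiners of Frenkel and Reshetikhin. Section 5 states and
proves the main theorem, and Section 6 draws some consequences.

\section{The $\uq$ and $\Zq$ algebras}

We fix an integer $k\ge2$ and $q=e^{-\lambda}$ with $\lambda>0$, and we write
\[
p=q^{2k},\qquad \po z=\prod_{n\ge0}(1-zp^n),\qquad
\theta(z)=\po z\po{p/z},\qquad [n]=\frac{q^n-q^{-n}}{q-q^{-1}},
\]
and $\delta(z)=\sum_{n\in\mathbb Z}z^n$. At level $k$ the algebra $\uq$ is
generated by $h$, $\alpha_n$ $(n\ne0)$ and $x^\pm(z)=\sum x^\pm_nz^{-n}$, with
$[h,\alpha_n]=0$, $[h,x^\pm_n]=\pm2x^\pm_n$ and
\begin{equation}\label{uq}
\begin{gathered}
{}[\alpha_n,\alpha_m]=\delta_{n+m,0}\frac{[2n][kn]}{n},\qquad
[\alpha_n,x^\pm(z)]=\pm\frac{[2n]}{n}q^{\mp k|n|/2}z^nx^\pm(z),\\
(z-q^{\pm2}w)x^\pm(z)x^\pm(w)=(q^{\pm2}z-w)x^\pm(w)x^\pm(z),\\
[x^+(z),x^-(w)]=\frac{\delta(q^{-k}z/w)\psi_+(q^{k/2}w)
-\delta(q^kz/w)\psi_-(q^{-k/2}w)}{q-q^{-1}},
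\end{gathered}
\end{equation}
where $\psi_\pm(z)=q^{\pm h}\exp\big(\pm(q-q^{-1})\sum_{n>0}\alpha_{\pm n}z^{\mp n}\big)$.
The eigenvalue of $h$ is called the charge.

The standard modules $V_a$, $1\le a\le k+1$, are graded by a degree
$d=0,1,2,\dots$, which $x_n^\pm$ and $\alpha_n$ lower by $n$. The part of degree
zero, called the top, is the irreducible $a$-dimensional $U_q(sl(2))$-module.
The character of $V_a$ is the classical one \cite{Lus}. (This holds for every
$0<q<1$: the proof by the Casimir operator applies, since the coefficients of
the universal $R$-matrix have no poles there \cite{KT}.) In particular
\begin{equation}\label{D}
D=d+\frac{a^2-1}{4(k+2)}-\frac{h^2}{4k}
\end{equation}
is bounded below on $V_a$. Also, for each $n$ and $\ep=\pm$, the copy of
$U_q(sl(2))$ with raising operator $x^\ep_n$, lowering operator $x^{-\ep}_{-n}$
and Cartan element $\ep h+kn$ acts locally finitely.

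Let $\Omega_a\subset V_a$ be the subspace killed by all $\alpha_n$ with $n>0$.
Then $V_a=S\otimes\Omega_a$, where $S$ is the Fock space of the $\alpha_n$, and
$x^\ep(z)=B^\ep(z)\otimes Z^\ep(z)$ with
\[
B^\ep(z)=\exp\Big(\ep\sum_{n>0}\frac{\alpha_{-n}}{[kn]}q^{-\ep kn/2}z^n\Big)
\exp\Big(-\ep\sum_{n>0}\frac{\alpha_{n}}{[kn]}q^{-\ep kn/2}z^{-n}\Big).
\]
By \cite{BV}, the relations (\ref{uq}) are equivalent to
\begin{gather}
(z-w)\big(g(w/z)^{-1}Z^\ep(z)Z^\ep(w)-g(z/w)^{-1}Z^\ep(w)Z^\ep(z)\big)=0,
\label{R1}\\
\begin{split}
f(w/z)Z^\ep(z)Z^{-\ep}(w)&-f(z/w)Z^{-\ep}(w)Z^\ep(z)\\
&=\frac{q^{\ep h}\delta(q^{-k}z/w)-q^{-\ep h}\delta(q^kz/w)}{q-q^{-1}},
\end{split}\label{R2}
\end{gather}
where $f$ and $g$ are the power series
\[
g(y)=(1-y)\frac{\po{pq^2y}}{\po{q^{-2}y}},\qquad
f(y)=\frac{\po{q^{k+2}y}}{\po{q^{k-2}y}}.
\]
The algebra $\Zq$ is generated by $h$ and the modes $Z_n^\pm$. The $\Omega_a$ are
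irreducible and pairwise inequivalent graded $\Zq$-modules. On the top,
$Z_0^\pm$ act as $x_0^\pm$.

\begin{prop}\label{unit}
$\Omega_a$ has a positive definite Hermitian form for which $h$ and $d$ are
symmetric and $(Z_n^+)^\dagger=Z^-_{-n}$. It also has a unitary operator $J$
which preserves $d$, reverses $h$, and interchanges $Z^+(z)$ and $Z^-(z)$.
\end{prop}

\begin{proof}
The relations (\ref{R1}), (\ref{R2}) are invariant under the antilinear
anti-automorphism $Z^\pm_n\mapsto Z^\mp_{-n}$, $h\mapsto h$, and under the
automorphism $Z^\pm_n\mapsto Z^\mp_n$, $h\mapsto-h$. The first makes the graded
antidual of $\Omega_a$ a module, and the second gives a twist of $\Omega_a$.
Tensored with $S$, each of these is an irreducible graded $\uq$-module with the
same top as $V_a$, so it is isomorphic to $V_a$. This gives $J$ and a
nondegenerate invariant form, both unique up to a scalar. The form is Hermitian
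once a highest weight vector $v$ is given norm one.

The scalar product of two monomials applied to $v$ is computed by normal
ordering with (\ref{R1}) and (\ref{R2}), as in \cite[Section 4]{BV}. It is
therefore continuous in $q\in(0,1]$. Monomials which form a basis of a weight
space at one value of $q$ have a nonsingular Gram matrix at nearby values. They
remain a basis there, since the dimension is constant. So the signature does not
depend on $q$. At $q=1$ the form is the restriction of the positive form on a
standard module. Finally, $J$ preserves the form up to a positive factor, which
we normalize to one.
\end{proof}

We now give two tools. A \emph{field} from $\Omega_a$ to $\Omega_b$ is a formal
series $X(\zeta)=\sum X_n\zeta^{-n}$, where $X_n$ lowers $d$ by $n$ and all $X_n$
change the charge by the same amount. It has \emph{order $n$ with respect to
$Z^\ep$} if
\begin{equation}\label{order}
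\beta(z/\zeta)X(\zeta)Z^\ep(z)=(z/\zeta)^n\gamma(\zeta/z)Z^\ep(z)X(\zeta)
\end{equation}
for some power series $\beta,\gamma$ with nonzero constant terms. A matrix
element of the left side has finitely many negative powers of $z$, and one of
the right side has finitely many positive powers. Hence both sides are
\emph{regular}, by which we mean that their matrix elements are Laurent
polynomials.

\begin{lem}\label{van}
A field of charge $c$ and of order $n$ with respect to $Z^\ep$ vanishes if
$\ep c+kn<0$.
\end{lem}

\begin{proof}
Choose a normally ordered exponential $B(\zeta)$ of the $\alpha_j$ whose two
contractions with $B^\ep(z)$ are $\beta/\beta(0)$ and $\gamma/\gamma(0)$. Then
$Y=B\otimes X$ satisfies $Yx_0^\ep={\rm const}\cdot\zeta^{-n}x_n^\ep Y$. Let
$v\in V_a$ satisfy $x_0^{-\ep}v=0$ and $\ep hv=-jv$. Then $(x_0^\ep)^{j+1}v=0$,
so $(x_n^\ep)^{j+1}Yv=0$. On the coefficients of $Yv$ the Cartan element
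$\ep h+kn$ is at most $-j-1$, and $(x_n^\ep)^{j+1}$ is injective on such vectors.
Thus $Yv=0$. The vectors $(x_0^\ep)^iv$ span $V_a$, so $Y=0$.
\end{proof}

\begin{lem}\label{top}
A field of order at most $1$ with respect to both $Z^+$ and $Z^-$ vanishes if
its matrix elements between the tops vanish.
\end{lem}

\begin{proof}
Every vector of positive degree is a sum of vectors $Z^\pm_{-j}v$ with $j>0$.
Indeed, a vector orthogonal to all of these is killed by all generators of
$\uq$ with positive index, so it lies in the top. The coefficient of $z^j$ in
(\ref{order}) expresses $\langle v',XZ^\ep_{-j}v\rangle$ through matrix elements
of $X$ for which the sum of the two degrees is smaller, because $2j>n$. The
coefficient of $z^{n-j}$ does the same for $\langle Z^{-\ep}_{-j}v',Xv\rangle$.
The claim follows by induction.
\end{proof}

\section{Relations in the $\Zq$ enveloping algebra}

By (\ref{R1}), the product of $Z^\ep(z_1)\cdots Z^\ep(z_n)$ with
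$\prod_{i<j}(z_i-z_j)/g(z_j/z_i)$ is antisymmetric, and hence regular. So
\[
Z^\ep(z_1)\cdots Z^\ep(z_n)=\prod_{i<j}g(z_j/z_i)\,E^\ep(z_1,\dots,z_n)
\]
with $E^\ep$ symmetric and regular. We move $Z^\ep(w)$ through a product of the
opposite sign with (\ref{R2}), and use
$f(q^{\mp k}y)/g(y)=(1-q^{\pm2}y)/(1-y)$. With $E=E^{-\ep}$ this gives
\begin{multline}\label{mixed}
\prod_jf(z_j/w)\,Z^\ep(w)E(z)-\prod_jf(w/z_j)\,E(z)Z^\ep(w)\\
=\sum_{\pm}\sum_j\frac{\pm q^{\pm\ep h}}{q-q^{-1}}\,\delta(q^{\mp k}w/z_j)
\prod_{i\ne j}\frac{z_j-q^{\pm2}z_i}{z_j-z_i}\,E(z_1,\dots,\widehat{z_j},\dots,z_n).
\end{multline}

The \emph{string} of length $l$ and centre $z$ consists of the points
$q^{2j-1-l}z$, $1\le j\le l$. Let $\Psi_l^\ep(z)$ be the value of $E^\ep$ on this
string, with $\Psi^\ep_0=1$. Then $\Psi_l^-(z)^\dagger=\Psi_l^+(1/\bar z)$. The
products of $g$ and $f$ over a string with centre $y$ are
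\[
g_l(y)=\frac{\po{q^{l-1}y}\po{pq^{l+1}y}}{\po{q^{-l-1}y}\po{pq^{1-l}y}},\qquad
f_l(y)=\frac{\po{q^{k+l-1}y}\po{q^{k+l+1}y}}{\po{q^{k-l-1}y}\po{q^{k-l+1}y}}.
\]
Only the two ends of a string contribute to (\ref{mixed}). With nonzero
constants $c_l^\pm$ we obtain
\begin{multline}\label{mixs}
f_l(z/w)Z^\ep(w)\Psi_l^{-\ep}(z)-f_l(w/z)\Psi_l^{-\ep}(z)Z^\ep(w)\\
=\sum_\pm c_l^\pm\,\delta(q^{\mp(k+1-l)}w/z)\,q^{\pm\ep h}\Psi_{l-1}^{-\ep}(q^{\pm1}z).
\end{multline}

The sign $\propto$ means equality up to a nonzero constant. Part (a) of the next
proposition is due to Ding and Miwa \cite{DM}, and versions of (b) and (c) are
found in \cite{DF,JKOPS}.

\begin{prop}\label{fus}
The following hold on $\Omega_a$, with constants independent of $a$.

{\rm(a)} $\Psi^\ep_{k+1}=0$. Hence $E^\ep$ vanishes whenever $k+1$ of its
arguments form a string.

{\rm(b)} $\Psi_k^-(z)\propto\sigma(-z)^{k-h}$, where $\sigma$ is unitary, has
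charge $-2k$, commutes with $D$, and satisfies
$\sigma Z^\pm(w)\sigma^{-1}=w^{\pm2}Z^\pm(w)$.

{\rm(c)} $\Psi_l^+(z)\Psi_k^-(z)\propto\Psi^-_{k-l}(z)$ for $1\le l\le k$.
\end{prop}

\begin{proof}
For $l=k+1$, multiply (\ref{mixs}) by $1-w/z$. We see that $\Psi^{-\ep}_{k+1}$
has order $1$ with respect to $Z^\ep$, and Lemma \ref{van} gives (a). For
$l\le k$ the two $\delta$-functions in (\ref{mixs}) sit at different points. So
$\Psi_l^-\ne0$, by induction on $l$.

We have
\[
f_k(y)^{-1}=(1-qy)(1-q^{-1}y),\qquad g_k(y)^{-1}=(1-q^{k+1}y)(1-q^{-k-1}y).
\]
Using (\ref{mixs}) for $Z^+$, and using (a) to cancel the poles of $g_k$ for
$Z^-$, we find
$Z^\pm(w)\Psi_k^-(z)=(z/w)^{\pm2}\Psi_k^-(z)Z^\pm(w)$. So the coefficient $X$ of
$z^c$ in $\Psi_k^-(z)z^h$ satisfies $XZ^\pm(w)=w^{\pm2}Z^\pm(w)X$. By
irreducibility it is zero or bijective. It shifts $D$ by $c-k$, and $D$ is
bounded below, so only $c=k$ occurs. This proves (b), except for unitarity.

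The $\delta$-term at $w=q^{-1}z$ in (\ref{mixs}) for $l=k$ gives (c) for $l=1$.
Suppose that (c) holds for some $l<k$. Multiply it on the left by $Z^+(w)$ and
take the residue at $w=q^{-l-1}z$. On the left, the simple pole of $g_l(z/w)$
gives $\Psi_{l+1}^+(q^{-1}z)\Psi_k^-(z)$. On the right, (\ref{mixs}) gives
$q^{-h}\Psi^-_{k-l-1}(q^{-1}z)$, since $f_{k-l}(q^{l+1})$ is finite and nonzero.
As $\Psi_k^-(z)=\Psi_k^-(q^{-1}z)q^{k-h}$, this is (c) for $l+1$. The case $l=k$
says that $\sigma^\dagger\sigma$ is a constant, which we normalize to one.
\end{proof}

For $\bl=(l_1,\dots,l_n)$ with $1\le l_i\le k$, let $E_\bl(z)$ be the value of
$E^-$ on the strings of lengths $l_i$ and centres $z_i$. The meromorphic
continuation of $\Psi^-_{l_1}(z_1)\cdots\Psi^-_{l_n}(z_n)$ is
\begin{equation}\label{O}
O_\bl(z)=\prod_{i<j}g_{l_il_j}(z_j/z_i)\,E_\bl(z),\qquad
g_{ll'}(y)=\prod_{j=1}^{l'}g_l(q^{2j-1-l'}y).
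\end{equation}
We have $g_{ll'}=g_{l'l}$, and we read off from $g_l$ that
\begin{equation}\label{poles}
\begin{gathered}
g_{ll'}\text{ has simple poles at }y=q^e,\quad e=|l-l'|+2,\,|l-l'|+4,\dots,l+l',\\
\text{and its other poles have }|y|\ge q^{l+l'-2k}.
\end{gathered}
\end{equation}
In particular, if all $l_i\le k-1$, then $O_\bl$ is holomorphic near the unit
torus $\T^n$. Exchanging two neighbouring pairs $(l_i,z_i)$ multiplies it by a
ratio $g_{ll'}(y)/g_{ll'}(1/y)$. This ratio is holomorphic near the unit circle
and has modulus one on it.

We shall also need the product of such an operator with an adjoint.

\begin{lem}\label{kin}
Let all $l_i$ and $l'_j$ be at most $k-1$, and put
\[
K(z,w)=O_\bl(z)\,q^{kD}\,O_{\bl'}(1/\bar w)^\dagger .
\]
Near the unit torus, the sum over intermediate states in a matrix element of
$K$ converges when all $|w_j|<|z_i|$. It continues meromorphically to a
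neighbourhood of the torus, with at most simple poles at $w_j=z_i$ for
$l'_j=l_i$. Suppose that the last entries of $\bl$ and $\bl'$ both equal $l$, and
call their variables $z,w$. Then the polar part at $w=z$ is
$\kappa_l(1-w/z)^{-1}K'$, where $K'$ is $K$ with these two entries removed, and
$\kappa_l\neq0$ depends only on $l,k,q$.
\end{lem}

\begin{proof}
From (\ref{D}) we get
$q^{kD}\Psi_l^+(w)=\Psi_l^+(q^kw)q^{-lh-l^2}q^{kD}$. By Proposition \ref{fus},
$K$ is therefore of the form (\ref{O}), up to monomials and constant operators,
with additional strings of lengths $k-l'_j$ and centres $q^kw_j$. The sum over
intermediate states is the Taylor expansion of the factors
$g_{l_i,k-l_j'}(q^kw_j/z_i)$.

At the pole $y=q^e$ of such a factor, the union of the two strings is a string of
length $(e+l_i+k-l_j')/2$. By Proposition \ref{fus}(a) the pole is cancelled if
this length exceeds $k$. With (\ref{poles}), the remaining poles have
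$e\le k-|l_i-l'_j|$. This proves the first two claims.

At $w=z$ the two strings merge into one of length $k$ and centre $q^{k-l}z$. The
residue is thus obtained by replacing the pair by a nonzero multiple of
$\Psi_k^-(q^{k-l}z)\Psi_k^-(q^kz)^{-1}q^{-lh}$. This is a constant, by
Proposition \ref{fus}(b).
\end{proof}

\section{Construction of the $Z_k$ model on the $\Zq$-modules}

A configuration of the chain is a path of heights $a_j\in\{1,\dots,k+1\}$,
$j\in\mathbb Z$, with $|a_j-a_{j+1}|=1$. Let $\A_N$ be the algebra of matrices
which act on paths $(a_{-N},\dots,a_N)$ and preserve both end points. The algebra
of local observables is $\A=\bigcup_N\A_N$. Put
\[
\{u\}=q^{u^2/(k+2)-u}\prod_{n\ge0}(1-q^{2u+(2k+4)n})(1-q^{-2u+(2k+4)(n+1)}).
\]
The face operator $W_j(u)\in\A$ of \cite{ABF} changes only $a_j$. It is the
identity if $a_{j-1}\ne a_{j+1}$. If $a_{j-1}=a_{j+1}=a$, its entries are
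\[
W^{aa}_{a\pm1,a\pm1}(u)=\frac{\{a\pm u\}\{1\}}{\{a\}\{1-u\}},\qquad
W^{aa}_{a\pm1,a\mp1}(u)=\frac{\sqrt{\{a-1\}\{a+1\}}\,\{-u\}}{\{a\}\{1-u\}}.
\]
It is unitary for imaginary $u$, and $W_j(0)=1$. Regime II is $-k/2<u<0$, and
the corresponding Hamiltonian is formally $\sum_jW_j'(0)$. We now represent $\A$
on the $\Zq$-modules, in four steps.

\medskip\noindent{\bf A. Vertex operators.}
We use two known facts about the intertwiners $V_a\to V_b\otimes\mathbb C^2_\zeta$.
First, for $|a-b|=1$ there is a nonzero intertwiner \cite{FR,DJO}. After a
rescaling of $\zeta$, its component $\Phi(\zeta)$ of charge $1$, which is
nonzero, satisfies \cite{KQS,Ma}
\begin{equation}\label{Phi}
[\Phi(\zeta),x^+(z)]=0,\qquad
[\alpha_n,\Phi(\zeta)]=\frac{[n]}nq^{k|n|/2}\zeta^n\Phi(\zeta).
\end{equation}
Hence $\Phi$ is the tensor product of an exponential of the $\alpha_n$,
independent of $a$ and $b$, with a field $\phi^+_{ba}(\zeta)$ from $\Omega_a$ to
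$\Omega_b$. Put $\hat\phi_{ba}(u)=q^{2uD}\phi^+_{ba}(1)q^{-2uD}$.

The second fact is the solution of the connection problem for the quantum
Knizhnik--Zamolodchikov equation \cite{FR,IIJMNT}, which we write as in
\cite{JKOPS}. All matrix elements of $\phi^+(\zeta_1)\phi^+(\zeta_2)$ converge in
a common punctured disc around $\zeta_2/\zeta_1=0$ and continue
meromorphically. With a suitable normalization,
\begin{equation}\label{FR}
\hat\phi_{cb}(u_2)\hat\phi_{ba}(u_1)=\nu(u_1-u_2)\sum_{b'}
W^{ca}_{bb'}(u_1-u_2)\,\hat\phi_{cb'}(u_1)\hat\phi_{b'a}(u_2).
\end{equation}
Here $\nu$ is a meromorphic function independent of the heights. It absorbs the
contraction of the exponentials and the diagonal entry of the $R$-matrix.

By (\ref{uq}) and (\ref{Phi}), the series
$(w-q\zeta)x^-(w)\Phi(\zeta)-(qw-\zeta)\Phi(\zeta)x^-(w)$ commutes with $x^+(z)$.
It has charge $-1$, so it vanishes by the proof of Lemma \ref{van}. We define
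$\phi^-_{ab}(\zeta)=\phi^+_{ba}(1/\bar\zeta)^\dagger$. Removing the exponentials
and taking adjoints, we obtain, with $y=z/\zeta$,
\begin{equation}\label{phiZ}
\begin{aligned}
A(y)\,\phi^\ep(\zeta)Z^\ep(z)&=A(1/y)\,Z^\ep(z)\phi^\ep(\zeta),
& A(y)&=\frac{\po{q^{k-1}y}}{\po{q^{k+1}y}},\\
C(y)\,\phi^\ep(\zeta)Z^{-\ep}(z)&=-y\,C(1/y)\,Z^{-\ep}(z)\phi^\ep(\zeta),\quad
& C(y)&=\frac{\po{qy}}{\po{q^{2k-1}y}}.
\end{aligned}
\end{equation}
Between the tops, a solution of (\ref{phiZ}) of charge $\ep$ commutes with
$Z_0^\ep$, so it is fixed by one matrix element. By Lemma \ref{top},
(\ref{phiZ}) determines $\phi^\ep_{ba}$ up to a constant. In particular
$J\phi^+_{ba}J^{-1}\propto\phi^-_{ba}$.

\medskip\noindent{\bf B. Difference relations.}
The operators
\[
N^\ep(\zeta;z_1,\dots,z_n)=\prod_jC(z_j/\zeta)\,\phi^\ep(\zeta)E^{-\ep}(z_1,\dots,z_n)
\]
are regular by (\ref{phiZ}).

\begin{lem}\label{diff}
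We have $N^\ep(\zeta;q^{-1}\zeta,q\zeta)=0$. For $s=\pm1$ we have
\[
N^\ep(\zeta;q^s\zeta)\propto\phi^{-\ep}(q^{s(k+2)}\zeta)\,q^{s\ep h/2}.
\]
\end{lem}

\begin{proof}
Combine (\ref{mixed}) with (\ref{phiZ}). The result has the form (\ref{mixed}),
with $N^\ep$ in place of $E$ and with extra factors $A(\zeta/w)$ and $A(w/\zeta)$
on the left. The term $(\pm,j)$ on the right acquires a constant and the factor
\[
A(q^{\pm k}z_j/\zeta)\,C(z_j/\zeta)=1-q^{\pm1}z_j/\zeta .
\]
For $(z_1,z_2)=(q^{-1}\zeta,q\zeta)$ all four terms vanish. So this field has
order $0$ with respect to $Z^\ep$. Its charge is $-3\ep$, and it is zero by Lemma
\ref{van}.

Let $X=N^\ep(\zeta;q^s\zeta)$ and $y=w/\zeta$. In the relation of $X$ with
$Z^\ep(w)$ one $\delta$-term survives, and multiplication by $1-q^{-s(k+1)}y$
removes it. The products of $X$ with $Z^{-\ep}(w)$ are multiples of
$N^\ep(\zeta;q^s\zeta,w)$, which is divisible by $1-q^sy$ by the first claim. Now
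use the following identities, together with the same ones for $-s$ and $1/y$:
\begin{gather*}
(1-q^{-s(k+1)}y)A(y)f(q^{-s}y)=C(q^{-s(k+2)}y),\\
(1-q^sy)\,g(q^{-s}y)/C(y)=1/A(q^{-s(k+2)}y).
\end{gather*}
They show that $Xq^{-s\ep h/2}$ satisfies the relations (\ref{phiZ}) of
$\phi^{-\ep}(q^{s(k+2)}\zeta)$.

It remains to see that $X\ne0$. Between the tops,
$X=\phi^\ep Z_0^{-\ep}-q^sZ_0^{-\ep}\phi^\ep$. If this vanished, its commutator
with $Z_0^\ep$ would give $[j]=q^s[j+1]$ for some integer $j$, which is
impossible.
\end{proof}

We draw two consequences. The first concerns convergence. Let $r$ be the infimum
of the radii of convergence, in $\zeta_2/\zeta_1$, of all matrix elements of
$\phi^\ep(\zeta_1)\phi^{\ep'}(\zeta_2)$ with $\ep'=\ep$. Let $r'$ be the same for
$\ep'=-\ep$. Conjugation by $J$ shows that the sign $\ep$ does not matter, and we
know that $r>0$. Put $\Lambda=C$ if $\ep'=\ep$, and $\Lambda=A$ otherwise. By
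(\ref{phiZ}), the matrix elements of
\[
M(z)=C(z/\zeta_1)\Lambda(z/\zeta_2)\,\phi^\ep(\zeta_1)\phi^{\ep'}(\zeta_2)Z^{-\ep}(z)
\]
are Laurent polynomials in $z$. Their coefficients are finite sums of matrix
elements of $\phi^\ep\phi^{\ep'}$ multiplied by monomials. Move $Z^{-\ep}$ past
the second factor and apply Lemma \ref{diff}. Up to a monomial,
\begin{equation}\label{M}
M(q^s\zeta_1)\propto\Lambda(q^{-s}\zeta_2/\zeta_1)\,
\phi^{-\ep}(q^{s(k+2)}\zeta_1)\phi^{\ep'}(\zeta_2)\,q^{s\ep h/2}.
\end{equation}
For $s=1$ this gives $r'\ge q^{-k-2}\min(r,1)$ and
$r\ge q^{-k-2}\min(r',q^{2-k})$. These inequalities exclude $0<r<1$. Therefore
\begin{equation}\label{radii}
r\ge q^{-2k},\qquad r'\ge q^{-k-2}.
\end{equation}

The second consequence concerns strings. If the arguments of $N^+$ contain a
string of length $l$ and centre $z$, Lemma \ref{diff} shows that $N^+$ is
divisible by $\prod_{j=1}^{l-1}(1-q^{2j-l}z/\zeta)$. Dividing by these factors,
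we get
\begin{equation}\label{phiE}
\prod_iC_{l_i}(z_i/\zeta)\,\phi^+(\zeta)E_\bl(z)
=\prod_i(-z_i/\zeta)C_{l_i}(\zeta/z_i)\,E_\bl(z)\phi^+(\zeta),
\end{equation}
where $C_l(y)=\po{q^ly}/\po{q^{2k-l}y}$. Since $C_k=1$, the operator
$\sigma\propto\Psi_k^-(-1)$ commutes with $\phi^+(1)$, and hence with
$\hat\phi(u)$.

\medskip\noindent{\bf C. Unitarity.}
Let $\Hh_{a,m}$ be the Hilbert completion of the part of $\Omega_a$ of charge
$m$. It is nonzero when $m\equiv a-1\pmod 2$. Put $\Hh_m=\bigoplus_a\Hh_{a,m}$.

\begin{prop}\label{iso}
For ${\rm Re}\,u=-k/4$, the operator $\hat\phi_{ba}(u):\Hh_{a,m}\to\Hh_{b,m+1}$ is
a nonzero multiple of an isometry, and its norm does not depend on $m$ or $u$.
For fixed $b$, the ranges for the different $a$ are orthogonal and span
$\Hh_{b,m+1}$. For ${\rm Re}\,u=k/4$ the same holds for the adjoints, with $a$
fixed.
\end{prop}

\begin{proof}
The last statement follows from the others by conjugation with $J$. Note that
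$\phi^+(\zeta)^\dagger=\phi^-(q^k\zeta)$ for $|\zeta|=q^{-k/2}$. Let $X$ be a
product of $\phi^+(\zeta)$ and $\phi^-(q^k\zeta)$, in either order. It converges
by (\ref{radii}). With $y=z/\zeta$, the infinite products in (\ref{phiZ})
telescope, and we get
\begin{equation}\label{X}
\begin{gathered}
(1-q^{1-k}y)\big(XZ^+(z)-q^{-1}Z^+(z)X\big)=0,\\
(1-q^{-1}y)\big(XZ^-(z)-qZ^-(z)X\big)=0.
\end{gathered}
\end{equation}
The operator $q^{-h/2}$ satisfies the same relations.

Let $Y$ be the value at $y=q^{k-1}$ of the regular operator
$(1-q^{1-k}y)XZ^+(z)$. Between the tops, $Y=XZ_0^+-q^{-1}Z_0^+X$. Suppose that
this vanishes. Then $Xq^{h/2}$ induces a map between the tops which preserves the
charge and commutes with $Z_0^+$. Such a map is zero if the two heights differ,
and is a scalar if they agree. By Lemma \ref{top}, $X$ is then zero or a multiple
of $q^{-h/2}$, respectively.

\smallskip\noindent
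\emph{Case I: $X=\phi^-_{a'b}(q^k\zeta)\phi^+_{ba}(\zeta)$.}
By (\ref{M}) with $s=-1$, $Y$ is a multiple of
$A(q^{1-k})\phi^+(q^{-2}\zeta)\phi^+(\zeta)q^{h/2}$. This is zero because
$A(q^{1-k})=0$. So $X$ is a multiple of $\delta_{aa'}q^{-h/2}$. When we pass to
$\hat\phi$, the term $-h^2/4k$ in $D$ cancels $q^{-h/2}$. This proves that we
have multiples of isometries with orthogonal ranges.

\smallskip\noindent
\emph{Case II: $X_a=\phi^+_{ba}(\zeta)\phi^-_{ab}(q^k\zeta)$.}
By Case I, $X_aq^{h/2}$ is a nonzero multiple of the projection $\Pi_a$ onto the
range. Here $Y\propto\phi^+(\zeta)\phi^+(q^{-2}\zeta)q^{h/2}$ by Lemma
\ref{diff}. Between the tops, $\phi^+\phi^+$ has charge $2$ and commutes with
$Z_0^+$, so it is a multiple of $Z_0^+$. If $1<b<k+1$, some nontrivial
combination of $X_{b-1}$ and $X_{b+1}$ therefore has $Y=0$ between the tops. So a
nontrivial combination of the mutually orthogonal nonzero projections
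$\Pi_{b\pm1}$ is a scalar. This forces $\Pi_{b-1}+\Pi_{b+1}=1$.

If $b=1$, the top has dimension one. By Lemma \ref{top}, every solution of
(\ref{X}) is then a multiple of $q^{-h/2}$. The case $b=k+1$ reduces to this one.
Indeed, the substitution $Z^\pm(z)\mapsto z^{\pm1}Z^\pm(z)$, $h\mapsto h+k$,
$d\mapsto d+(h+k)/2$ preserves (\ref{R1}), (\ref{R2}) and (\ref{X}), and turns
$\Omega_{k+1}$ into $\Omega_1$.
\end{proof}

Let $u$ be imaginary. We normalize $\phi^+_{ba}$ so that the adjoint of
\[
U_{ba}(u)=\hat\phi_{ba}(u+k/4)
\]
is an isometry. We choose $c_{ba}>0$ so that $c_{ba}\hat\phi_{ba}(u-k/4)$ is an
isometry. In either normalization the matrix $\nu W^{aa}$ in (\ref{FR}) is
conjugated by a diagonal matrix, and the result is unitary by Proposition
\ref{iso}. The off-diagonal entries of $W^{aa}$ are equal and not identically
zero, so both conjugations are by phases only. We adjust the phases of the
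$\phi^+_{ba}$ so that (\ref{FR}) holds as written. We also learn that
$c_{a,a+1}c_{a+1,a}$ does not depend on $a$. Hence $c_{ba}=\mu w_a/w_b$ with
positive $\mu$ and $w_a$. Define
\[
\rho=w_aq^{kD}\ \text{ on }\Hh_{a,m},\qquad \Ut_{ba}(u)=\rho^{-1}U_{ba}(u)\rho .
\]
Then $\sum_aU_{ba}\rho^2U_{ba}^\dagger=\mu^{-2}\rho^2$, which gives
$\Tr_{\Hh_{m+1}}\rho^2=\mu^2\Tr_{\Hh_m}\rho^2$. These traces are finite, and they
are periodic in $m$ because of $\sigma$. So $\mu=1$, and the $\Ut_{ba}(u)$ are
isometries. We scale the $w_a$ so that $\Tr_{\Hh_m}\rho^2=1$.

\medskip\noindent{\bf D. The Hilbert space and the transfer matrix.}
For $m\equiv m'\pmod2$, let $\F_{m,m'}$ be the space of families $F=(F_a)$ of
Hilbert--Schmidt operators $F_a:\Hh_{a,m'}\to\Hh_{a,m}$, with
$\langle F,G\rangle=\sum_a\Tr F_a^\dagger G_a$. The labels $m'$ and $m$ matter
only modulo $2k$, and specify the vacua at the two ends of the chain. We write
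$U=U(0)$ and $\Ut=\Ut(0)$. For a path $\pi=(a_{-N},\dots,a_N)$ put
\begin{equation}\label{path}
F_\pi=U_{a_Na_{N-1}}\cdots U_{a_1a_0}\,F_{a_0}\,
\Ut_{a_0a_{-1}}\cdots\Ut_{a_{1-N}a_{-N}}.
\end{equation}
By Proposition \ref{iso}, $F\mapsto(F_\pi)$ is a unitary map onto the direct sum,
over $\pi$, of the spaces of Hilbert--Schmidt operators
$\Hh_{a_{-N},m'-N}\to\Hh_{a_N,m+N}$. We let $\A_N$ act on the index $\pi$. These
actions are compatible, and they define a $*$-representation of $\A$ on
$\F_{m,m'}$.

For imaginary $u$, the same proposition shows that
\begin{equation}\label{T}
(T(u)F)_b\,\Ut_{ba}(u)=U_{ba}(u)F_a
\end{equation}
defines a unitary operator $T(u):\F_{m,m'}\to\F_{m+1,m'+1}$. The operator $T(0)$
is the translation by one site. In general $T(u)$ is the row-to-row transfer
matrix, in the following sense. For every $N$,
\begin{equation}\label{row}
T(0)^{-1}T(u)=L_N(u)\,W_{1-N}(u)W_{2-N}(u)\cdots W_{N-1}(u)\,R_N(u),
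\end{equation}
where the two tails $L_N(u)$ and $R_N(u)$ are unitary and commute with
$\A_{N-1}$.

To see this, put $G=T(u)F$ and $F'=T(0)^{-1}G$. Write down $F'_\pi$ with its last
factor $\Ut$ replaced by $\Ut(u)$. Using $UF'=G\Ut$, the relation (\ref{FR}), and
$G\Ut(u)=U(u)F$, move the argument $u$ to the first factor. Each exchange
produces one face operator and the phase $\nu(u)$. We end with (\ref{path}) for
$F$, with its first factor replaced by $U(u)$. Changing the argument of an
outermost factor in (\ref{path}) does not affect the action of $\A_{N-1}$. This
gives (\ref{row}).

\section{Diagonalization of the transfer matrix}

A \emph{type} for $\F_{m,m'}$ is a sequence $1\le l_1\le\dots\le l_n\le k-1$,
with $n\ge0$, such that $m'-m=2\sum l_i+2kj$ for an integer $j$. For $z\in\T^n$
we define a matrix from $\Hh_{m'}$ to $\Hh_m$ by
\[
|z\rangle_\bl=\prod_i|\kappa_{l_i}|^{-1/2}\;\rho^{1/2}\sigma^jO_\bl(z)\rho^{1/2}.
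\]
For $n=0$ this is the vacuum $\sigma^j\rho$. Let $dz$ be the normalized Lebesgue
measure on $\T^n$. Let $\Delta_\bl\subset\T^n$ be the set where
$\arg z_i<\arg z_{i+1}$ whenever $l_i=l_{i+1}$, with arguments taken in
$[0,2\pi)$. The one-particle eigenvalues will be
\[
\tau_l(u;z)=q^{2ul/k}\,t_l(q^{-2u}z),\qquad
t_l(y)=-y\,\frac{\theta(q^l/y)}{\theta(q^ly)}.
\]
Let $\varepsilon_l(z)=\partial_u\log\tau_l(u;z)|_{u=0}$. Expanding the logarithm
and applying Poisson summation, we find
\begin{equation}\label{eps}
\begin{aligned}
\varepsilon_l(e^{i\vartheta})
&=2\lambda\Big(\frac{k-l}k+\sum_{n\ne0}\frac{[(k-l)n]}{[kn]}e^{in\vartheta}\Big)\\
&=\frac{2\pi}k\sum_{n\in\mathbb Z}
\frac{\sin(\pi l/k)}{\cosh\big(\pi(\vartheta+2\pi n)/k\lambda\big)-\cos(\pi l/k)}>0.
\end{aligned}
\end{equation}

\begin{thm}\label{main}
Let $k\ge2$, $0<q<1$ and $m\equiv m'\pmod 2$.

{\rm(i)} The map
\[
\iota:\ \bigoplus_\bl L^2(\Delta_\bl)\longrightarrow\F_{m,m'},\qquad
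(\chi_\bl)\longmapsto\sum_\bl\int_{\Delta_\bl}\chi_\bl(z)\,|z\rangle_\bl\,dz,
\]
where $\bl$ runs over all types, is isometric and onto.

{\rm(ii)} Under $\iota$, the transfer matrix $T(u)$ is multiplication by
$\prod_i\tau_{l_i}(u;z_i)$. In particular it continues analytically to a
contraction for $-k/2\le{\rm Re}\,u\le0$.

{\rm(iii)} Let $H$ be the self-adjoint operator of multiplication by
$\sum_i\varepsilon_{l_i}(z_i)$. Then $H$ is the Hamiltonian of the chain: each
$X\in\A$ preserves its domain, and $[H,X]=\sum_j[W_j'(0),X]$.

{\rm(iv)} The algebra $\A$ acts irreducibly on $\F_{m,m'}$.
\end{thm}

The proof takes the rest of this section. For a function $\chi$ on the whole
torus we also write $\iota(\chi)=\int_{\T^n}\chi(z)|z\rangle_\bl\,dz$. The
integral is taken matrix element by matrix element. By the exchange property of
$O_\bl$, it equals the integral over $\Delta_\bl$ with a function $\chi^{\rm s}$
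in place of $\chi$. Here $\chi^{\rm s}$ is the sum of the permuted values of
$\chi$, multiplied by the exchange phases. We call $\chi$ \emph{analytic} if it
is holomorphic near $\T^n$. The corresponding $\chi^{\rm s}$ are dense in
$L^2(\Delta_\bl)$. The letters $v,v',e,e'$ denote vectors of the $\Omega_a$, that
is, of finite degree.

\medskip\noindent{\bf A. The eigenvalue equation.}
Let $F=\iota(\chi)$ with $\chi$ analytic. In the integral for $F^\dagger$ we may
shrink the contours slightly. Lemma \ref{kin} then shows that
$\|F^\dagger v\|<\infty$. By Proposition \ref{fus}, $F^\dagger$ is of the same
form as $F$, so $\|Fv\|<\infty$ too.

Both sides of (\ref{phiE}) are regular, and $1/C_l(y)$ is holomorphic for
$|y|<q^{-1}$. So $\phi^+(\zeta)E_\bl(z)$ and $E_\bl(z)\phi^+(\zeta)$ both
converge when all variables are near the unit circle. Their ratio is
$\prod_it_{l_i}(z_i/\zeta)$. Next, by the definition of $U$ and $\Ut$,
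\[
\rho^{-1/2}U_{ba}(u)\rho^{1/2}=\rho^{1/2}\Ut_{ba}(u)\rho^{-1/2}
=(w_a/w_b)^{1/2}\hat\phi_{ba}(u).
\]
With $\zeta=q^{2u}$, the operator $\hat\phi_{ba}(u)$ is a scalar multiple of
$\phi^+_{ba}(\zeta)\zeta^{-h/2k}$. As $\Psi^-_l$ has charge $-2l$, we obtain
\begin{equation}\label{eig}
U_{ba}(u)\,\iota(\chi)=\iota\Big(\chi\prod_i\tau_{l_i}(u;z_i)\Big)\,\Ut_{ba}(u)
\end{equation}
as an identity of matrix elements.

We need an iterated form of this identity. By Proposition \ref{iso} and the three
lines theorem, $\phi^+(\zeta)$ is bounded on $\Hh_m$ for
$q^{k/2}\le|\zeta|\le q^{-k/2}$. So any product
$\phi^+(\zeta_1)\cdots\phi^+(\zeta_N)$ converges near $\zeta_i=1$. We may then
iterate (\ref{phiE}), put all $\zeta_i=1$, and repeat the argument above. For a
path $\pi$ with $2kN$ steps, let $U_\pi$ be $\sigma^N$ times the product of the
$U$ along $\pi$. Define $\Ut_\pi$ in the same way. These operators preserve the
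charge. Since $\sigma\Psi^-_l(z)\sigma^{-1}=z^{-2l}\Psi_l^-(z)$, we get
\begin{equation}\label{iter}
U_\pi F=F_N\Ut_\pi,\qquad F_N=\iota\Big(\chi\prod_is_{l_i}(z_i)^N\Big),\qquad
s_l(z)=t_l(z)^{2k}z^{-2l}.
\end{equation}
On the unit circle $|s_l|=1$, and $zs_l'/s_l=k\varepsilon_l/\lambda>0$. Therefore
$|s_l|>1$ just outside the circle, and $|s_l|<1$ just inside.

\medskip\noindent{\bf B. Orthonormality.}
Let $F'=\iota(\chi')$, with $\chi'$ analytic of type $\bl'$. We claim that
\begin{equation}\label{lim}
\lim_{N\to\infty}\langle F_N^\dagger v,F_N'^\dagger v'\rangle
=\delta_{\bl\bl'}\,\langle\chi'^{\rm s},\chi^{\rm s}\rangle\,\langle v,\rho^2v'\rangle.
\end{equation}
By Lemma \ref{kin}, the scalar product on the left is an integral over
$|z_i|=1$ and $|w_j|=1-\eta$, for a small $\eta>0$. The integrand is a matrix
element of $K(z,w)$ multiplied by
\[
\chi(z)\,\overline{\chi'(1/\bar w)}\ \prod_is_{l_i}(z_i)^N\prod_js_{l'_j}(w_j)^{-N}.
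\]
Move the $w_j$ to $|w_j|=1+\eta$, one at a time. To compute the residue at
$w_j=z_i$, first bring these two variables to the last places by exchanges. The
residue is then a product of exchange factors with a kernel $K$ in fewer
variables, so the procedure can be repeated.

A term in which some $w_j$ remains on the outer circle tends to zero
exponentially. So does a term in which some $z_i$ remains unpaired, as we see by
shrinking its contour. In the other terms the powers of $s_l$ cancel. These terms
occur only if $\bl=\bl'$, and they correspond to the permutations which preserve
$\bl$. Their sum is the right side of (\ref{lim}) multiplied by
$\prod_i\kappa_{l_i}/|\kappa_{l_i}|$. The case $n=1$, $F=F'$, $v=v'$ shows that
$\kappa_l>0$. This proves (\ref{lim}).

For a trace class operator $Y=(Y_a)$ on $\Hh_m$ put
$\Gamma_N(Y)=\sum_\pi U_\pi YU_\pi^\dagger$. The maps $\Gamma_N$ are positive,
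preserve the trace, and fix $\rho^2$. Hence the sequence $\Gamma_N(Y)$ is
\emph{tight}: it is approximated in trace norm by its truncations to finite
degree, uniformly in $N$. This is clear when $0\le Y\le c\rho^2$, and such $Y$
span a dense subspace.

Take finitely many orthonormal vectors $e_i$ of charge $m'$, each in one of the
$\Omega_a$, and let $Y=\sum_i(Fe_i)(Fe_i)^\dagger$. The nonzero vectors
$\Ut_\pi e_i$ are orthonormal. So (\ref{iter}) and Bessel's inequality give
\[
\langle v,\Gamma_N(Y)v\rangle=\sum_{\pi,i}|\langle F_N^\dagger v,\Ut_\pi e_i\rangle|^2
\le\|F_N^\dagger v\|^2 .
\]
By (\ref{lim}) and tightness, $\sum_i\|Fe_i\|^2=\Tr\Gamma_N(Y)\le\|\chi^{\rm s}\|^2$.
Thus $F$ is a Hilbert--Schmidt operator, and so is every $F_N$.

Now (\ref{iter}) is an identity of bounded operators, and it gives
$\Gamma_N(FF'^\dagger)=F_NF_N'^\dagger$. By tightness, (\ref{lim}) improves to
\begin{equation}\label{tr}
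\Gamma_N(FF'^\dagger)\longrightarrow
\delta_{\bl\bl'}\langle\chi'^{\rm s},\chi^{\rm s}\rangle\,\rho^2
\qquad\text{in trace norm.}
\end{equation}
Taking traces, we see that $\iota$ is an isometry. Comparing (\ref{eig}) with
(\ref{T}), we obtain the formula for $T(u)$ on the range of $\iota$. The function
$\tau_l$ is bounded and holomorphic in the strip $-k/2\le{\rm Re}\,u\le0$, and
has modulus one on its boundary. So (i) and (ii) will follow once we know that
$\iota$ is onto.

\medskip\noindent{\bf C. Completeness.}
Let $P_n$ be the projection onto the range of $\iota$ on the types of length $n$,
and let $P=\sum_nP_n$. We call $F\in\F_{m,m'}$ \emph{finite} if it is a finite sum
of operators $ve^\dagger$. For finite $F$, the wave function of $P_nF$ on
$\Delta_\bl$ is $\overline{\Tr F^\dagger|z\rangle_\bl}$. On the torus it has the
form
\begin{equation}\label{wf}
\chi(z)=\prod_{i<j}g_{l_il_j}(z_i/z_j)\times(\text{a Laurent polynomial}).
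\end{equation}
The product $\chi(z)|z\rangle_\bl$ is invariant under permutations of the pairs
$(l_i,z_i)$. So we may integrate it over the whole torus and divide by the number
of permutations preserving $\bl$. A mode of $Z^\pm$ changes the degree by a fixed
amount, so it can be multiplied into any matrix from the left.

\begin{lem}\label{jac}
Let $Z$ be a mode of $Z^+$ or $Z^-$, and let $F$ be finite. Then $ZP_nF$ is a
Hilbert--Schmidt operator in the range of $P_{n-1}+P_n+P_{n+1}$. Moreover,
\[
\|P_{n+1}ZP_nF\|\le c\sqrt{n+1}\,\|P_nF\|
\]
with $c$ independent of $n$.
\end{lem}

\begin{proof}
Let $Z$ be a mode of $Z^-$. Moving it past $\rho^{1/2}$ gives a constant which
depends only on $Z$ and $m$. Moving it past $\sigma^j$ shifts its index. We are
left with an integral of $w^MO_{(1,\bl)}(w,z)$ over a large circle in $w$, for
some integer $M$. Shrink this circle to $|w|=1$.

The integral over $|w|=1$ gives a state with $n+1$ particles. Its wave function
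is $w^M\chi(z)$ on $\T\times\Delta_\bl$. When we reorder the particles, at most
$n+1$ terms contribute at each point. This gives the stated bound.

By (\ref{poles}), the only poles crossed are $w=q^{-l_i-1}z_i$. To treat one of
them, reorder the particles so that $i=1$, and write $l=l_1$. The point $w$
extends the first string. So the residue is a monomial times
\[
\chi(z)\,O_{(l+1,l_2,\dots,l_n)}(q^{-1}z_1,z_2,\dots,z_n).
\]
Apart from Laurent polynomials, this depends on $z_1$ through the factors
\[
g_{l\,l_j}(z_1/z_j)\,g_{l+1,l_j}(qz_j/z_1),\qquad j\ge2 .
\]
By (\ref{poles}) they have no pole in $q\le|z_1|\le1$. So we may move the contour
to $|z_1|=q$, which puts the centre $q^{-1}z_1$ on the unit circle. If $l+1<k$,
the result is an $n$-particle state with a bounded wave function. If $l+1=k$, the
first string is $\sigma$ times a monomial, and the result is an
$(n-1)$-particle state.

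For a mode of $Z^+$ we use Proposition \ref{fus}. It allows us to write the states
$|z\rangle_\bl$ with strings of $E^+$ of lengths $k-l_i$, and the wave functions
again have the form (\ref{wf}). The same contour shifts apply. On $|w|=1$, the
current $Z^+(w)$ is a constant times $\sigma^{-1}\Psi^-_{k-1}(w)$ times a phase.
So the same bound holds.
\end{proof}

Let $F$ and $G$ be finite, with $ZF$ and $G$ in the same sector. Write
$P_{\le N}=\sum_{n\le N}P_n$. By Lemma \ref{jac},
\begin{align*}
\langle Z^\dagger G,P_{\le N}F\rangle
&=\langle P_{\le N}G,ZP_{\le N}F\rangle+\langle P_{N+1}G,ZP_NF\rangle,\\
\langle P_{\le N}G,ZF\rangle
&=\langle Z^\dagger P_{\le N}G,P_{\le N}F\rangle+\langle Z^\dagger P_NG,P_{N+1}F\rangle .
\end{align*}
The first terms on the right are equal. Indeed, they are absolutely convergent
sums over blocks of fixed degrees, and they agree block by block. The second
terms are bounded by
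\[
c\sqrt{N+1}\,\big(\|P_{N+1}G\|\,\|P_NF\|+\|P_NG\|\,\|P_{N+1}F\|\big).
\]
The expression in parentheses is summable in $N$, while $(N+1)^{-1/2}$ is not. So
this bound tends to zero along a subsequence. We conclude that
\begin{equation}\label{comm}
\langle Z^\dagger G,PF\rangle=\langle G,PZF\rangle .
\end{equation}

Fix $m'$ and homogeneous vectors $e\in\Omega_a$, $e'\in\Omega_{a'}$ of charge
$m'$. Define a pairing of $\Omega_{a'}$ with $\Omega_a$ by
$(v',v)\mapsto\langle v'e'^\dagger,P(ve^\dagger)\rangle$, with the value zero when
$v$ and $v'$ have different charges. Conjugation by $e^{itd}$ rotates the $z_i$
and multiplies $|z\rangle_\bl$ by a phase, so it commutes with $P$. The pairing
is therefore homogeneous. By (\ref{comm}) it defines a homomorphism of
$\Zq$-modules $\Omega_a\to\Omega_{a'}$. By Schur's lemma, it equals
$\delta_{aa'}\langle v',v\rangle$ times a number which depends only on $e$ and
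$e'$.

In other words, $PF=FQ$ for a bounded operator $Q$ on $\Hh_{m'}$ which does not
depend on $m$. Now take $m=m'$ and $F=\rho$. Since $P\rho=\rho$ and $\rho$ is
injective, $Q=1$. Hence $P=1$ in every sector. This proves (i) and (ii).

\medskip\noindent{\bf D. The Hamiltonian and irreducibility.}
Let $V(u)=T(0)^{-1}T(u)$, with $u$ imaginary. For $X\in\A$ put
$X'=\sum_j[W_j'(0),X]$, which is a finite sum. Choose $N$ so large that $X$ and
$X'$ lie in $\A_{N-1}$. Then (\ref{row}) gives
\[
V(u)XV(u)^{-1}=X+uX'+O(u^2)
\]
in operator norm. If $F$ and $G$ have finitely many particles, (ii) gives
$V(u)F=F+uHF+O(u^2)$, and likewise for $G$. Differentiating
$\langle G,V(u)XF\rangle$ at $u=0$, we get
$\langle HG,XF\rangle=\langle G,(XH+X')F\rangle$. Such vectors form a core for
$H$, so (iii) follows.

By (\ref{tr}) and completeness, $\Gamma_N(Y)\to(\Tr Y)\rho^2$ in trace norm for
every trace class $Y=(Y_a)$. Fix $a$. The algebra $\A$ contains the left
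multiplications of $F_a$ by $U_\pi^\dagger U_{\pi'}$, where $\pi$ and $\pi'$
start at $a$ and have the same length and the same end point. Let $X$ be a
bounded operator on $\Hh_{a,m}$ which commutes with all of these. For each $N$ we
can write $X=\sum_\pi U_\pi^\dagger X_NU_\pi$ with $\|X_N\|\le\|X\|$. If $Y$ is a
traceless operator on $\Hh_{a,m}$, then
$\Tr YX=\Tr\Gamma_N(Y)X_N\to0$. So $X$ is a scalar.

The weak closure of $\A$ therefore contains all left multiplications of $F_a$.
Conjugation by $J$ turns $U_{ba}$ into a multiple of $\Ut_{ab}^\dagger$, so it
also contains all right multiplications. An operator which commutes with $\A$ is
thus a function of the height $a_0$. Since $\A$ contains operators which change
$a_0$ by $2$, this function is constant. This proves (iv), and completes the
proof of Theorem \ref{main}. \qed

\section{Conclusions}

We have shown that $\Zq$ is a dynamical symmetry of the off-critical $Z_k$ model,
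as expected in \cite{BV}. Its currents generate the whole Hilbert space from the
vacuum, and they diagonalize the transfer matrix. The spectrum is the one
predicted in \cite{BR,JKOPS}, and there are no other states in these sectors.

Several facts follow at once from Theorem \ref{main}. In $\F_{m,m}$, the vector
$\rho$ is the only eigenvector of $H$, up to a scalar. The rest of the spectrum
is absolutely continuous and is bounded below by
$\min_{l,z}\varepsilon_l(z)>0$. Hence $X\mapsto\langle\rho,X\rho\rangle$ is a
pure ground state of the infinite chain, with a gap, however close $q$ is to the
critical value $1$. As $q\to1$, (\ref{eps}) shows that
$\varepsilon_l(-1)/\varepsilon_1(-1)$ tends to $\sin(\pi l/k)/\sin(\pi/k)$, the
mass ratio of the $Z_k$ scattering theory. Finally, for $X,Y\in\A$, Parseval's
identity gives
\[
\langle X\rho,e^{-itH}Y\rho\rangle=\sum_\bl\int_{\Delta_\bl}
\overline{X_\bl(z)}\,Y_\bl(z)\,e^{-it\sum_j\varepsilon_{l_j}(z_j)}\,dz,
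\]
where $(X_\bl)=\iota^{-1}(X\rho)$ are the form factors of $X$. So the form factor
expansion of every two-point function converges absolutely to that function.

We have worked throughout on the infinite lattice. We have not classified all of
its ground states, nor estimated how finite chains approach it. The completeness
argument needed only the irreducibility of the modules, the position of the poles
of the fused currents, and the fact that bound state terms preserve the number of
particles. It is natural to try it for ${\cal Z}$ algebras of higher rank and for
other models with bound states.

\end{document}
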